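\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\pt}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cyl}{Cyl}
\numberwithin{equation}{section}

\title{Nearly optimal stochastic homogenization of the G equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
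\begin{abstract}
We show that the G equation in an isotropic incompressible environment with finite range of dependence homogenizes at rate $\varepsilon^{1-\chi}$, for any $\chi>0$, once the dimension is large in terms of $\chi$. No rate better than $\varepsilon$ is possible. More generally, we prove that the fluctuation exponent of isotropic first-passage percolation tends to zero as the dimension tends to infinity.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the rate at which solutions of the G equation
\begin{equation}\label{G}
\begin{cases}
\partial_t u^\varepsilon=|Du^\varepsilon|+V(\varepsilon^{-1}x)\cdot Du^\varepsilon&\text{in }(0,\infty)\times\R^d,\\
u^\varepsilon(0,\cdot)=u_0&\text{in }\R^d
\end{cases}
\end{equation}
converge as $\varepsilon\to0^+$. Here $V$ is a random divergence-free vector field of arbitrary strength, and the level sets of $u^\varepsilon$ describe a flame in a moving fluid. When the law of $V$ is isotropic, the limit solves
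\begin{equation}\label{Gbar}
\partial_t\overline u=\mu^{-1}|D\overline u|,\qquad \overline u(0,\cdot)=u_0,
\end{equation}
for a constant $\mu>0$.

If $V$ has finite range of dependence, Cooperman~\cite{Coop} proved that the error is at most $\varepsilon^{1/2}$, up to logarithms. The true error should be $\varepsilon^{1-\chi}$, where $\chi$ is the fluctuation exponent of the underlying first-passage percolation. This exponent is predicted to equal $\frac13$ in the plane and to tend to zero as $d\to\infty$; see~\cite{ADH}. We prove the second prediction for isotropic environments.

\begin{mainthm}\label{thm:homog}
For every $\chi>0$ there is $d_0(\chi)$ such that the following holds for all $d\ge d_0$. Let $V$ be a random divergence-free vector field on $\R^d$ which is isotropic, has unit range of dependence, and satisfies $\|V\|_{C^{1,1}}\le L$ for a constant $L$. Then there are constants $C_0,c_0>0$ and a random variable $T_0$, with $\E[\exp(T_0^{c_0})]<\infty$, such that
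\[|u^\varepsilon(t,x)-\overline u(t,x)|\le C_0\Lip(u_0)\,t^{\chi}\varepsilon^{1-\chi}\]
for all Lipschitz $u_0$, all $\varepsilon>0$, all $t\ge\varepsilon T_0$ and all $|x|\le t$.
\end{mainthm}

The threshold $d_0$ depends neither on $L$ nor on the law of $V$. The limiting exponent $1$ is optimal unless $V\equiv0$. Indeed, an almost sure error $o(\varepsilon)$ for $u_0(x)=x_1$ would give $u^1(T+t,x)-T/\mu\to x_1+t/\mu$ locally uniformly as $T\to\infty$. This limit would solve the equation in \eqref{G} with $\varepsilon=1$, so $V\cdot e_1$ would be constant, and $V\equiv0$ by isotropy.

Theorem~\ref{thm:homog} follows from a statement about passage times $\theta(a,b)$. It applies to the environments of Section~\ref{sec:assumptions}, which also include Riemannian first-passage percolation.

\begin{mainthm}\label{thm:fpp}
For every $\chi>0$ there is $d_0(\chi)$ such that, for every $d\ge d_0$ and every environment on $\R^d$ satisfying \textup{(A1)--(A3)}, there are $C_0,c_0>0$ with
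\[\P\big[\,|\theta(0,x)-\mu|x||>\lambda|x|^{\chi}\,\big]\le C_0\exp(-\lambda^{c_0})\qquad\text{for all }|x|\ge1,\ \lambda\ge0.\]
In particular, $\Var[\theta(0,x)]\le C_0|x|^{2\chi}$ and $0\le\E[\theta(0,x)]-\mu|x|\le C_0|x|^\chi$. Moreover, with probability at least $1-C_0\exp(-|x|^{c_0})$, every geodesic from $0$ to $x$ stays within distance $|x|^{1/2+\chi}$ of the line $\R x$.
\end{mainthm}

We do not estimate $d_0$, which is very large in our proof, and the results say nothing new in dimensions two and three. Nor do they decide whether the exponent vanishes above some critical dimension.

\subsection{Prior work}
The G equation was homogenized in periodic flows by Xin--Yu~\cite{XY} and Cardaliaguet--Nolen--Souganidis~\cite{CNS}, and in stationary ergodic flows by Nolen--Novikov~\cite{NN} for $d=2$ and Cardaliaguet--Souganidis~\cite{CS} in general. Under finite range of dependence, Armstrong--Cardaliaguet--Souganidis~\cite{ACS} obtained algebraic rates for coercive equations, and Cooperman~\cite{Coop,Coop2} obtained the exponent $\frac12$ for the G equation.

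That exponent comes from the bounds of Kesten~\cite{Kesten} and Alexander~\cite{Alex97} in first-passage percolation. Benjamini--Kalai--Schramm~\cite{BKS} improved the variance bound by a logarithm. For rotationally invariant models, a power was gained by Basu--Sidoravicius--Sly~\cite{BSS} in the plane and by Armstrong--Bou-Rabee~\cite{ABR} in every dimension. The latter paper is the closest to ours. It bounds the fluctuations by $|x|^{1/2-\delta}$ for some small $\delta>0$. We know of no earlier bound on the fluctuation exponent that tends to zero with the dimension.

Several of our tools are borrowed. Arguing at a well-chosen scale of an isotropic model goes back to Alexander~\cite{Alex20} and to~\cite{BSS}. The chaining in Lemma~\ref{lem:connect} follows~\cite{ABR}, and the parallel trials in Lemma~\ref{lem:tube} resemble an argument in~\cite{OpenAI}. What we add to these estimates is that their constants are independent of $d$. Bending the environment by a measure-preserving shear is a standard device; see Dembin--Elboim--Hadas--Peled~\cite{DEHP}. Lemma~\ref{lem:sep} is a substitute for the van den Berg--Kesten inequality~\cite{BK}, and the proof of Lemma~\ref{lem:bend} uses Shannon's idea of a random code. The main new ingredient is Proposition~\ref{prop:amp}.

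\subsection{Assumptions}\label{sec:assumptions}
An \emph{environment} is a random pair of continuous functions $V\colon\R^d\to\R^d$ and $\kappa\colon\R^d\to(0,\infty)$, with $|V|+\kappa$ bounded by a deterministic constant. A \emph{path} is a Lipschitz curve $X\colon[0,T]\to\R^d$ with $|\dot X-V(X)|\le\kappa(X)$ almost everywhere, and $T$ is its \emph{duration}. The passage time $\theta(a,b)$ is the least duration of a path from $a$ to $b$. By compactness it is attained when finite, and a minimizer is a \emph{geodesic}. We put
\[\theta^*(a,b):=\sup\{\theta(a',b'):|a'-a|\le1,\ |b'-b|\le1\}.\]
We assume the following.
\begin{itemize}
\item[(A1)] \emph{Isotropy.} The law of $(V,\kappa)$ is invariant under translations and rotations, where a rotation $O$ sends $(V,\kappa)$ to $(OV\circ O^{-1},\kappa\circ O^{-1})$.
\item[(A2)] \emph{Unit range of dependence.} The restrictions of $(V,\kappa)$ to two sets at distance greater than $1$ are independent.
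\item[(A3)] \emph{A rough rate.} There are $\mu,C_0>0$ such that, for all $x\in\R^d$ and $\lambda\ge0$,
\begin{align}
\P\big[\,|\theta(0,x)-\mu|x||>\lambda(1+|x|)^{3/4}\big]&\le C_0e^{-\sqrt\lambda/C_0},\label{rough}\\
\P\big[\theta^*(0,x)>C_0|x|+\lambda\big]&\le C_0(1+|x|)^de^{-\sqrt\lambda/C_0}.\label{control}
\end{align}
\end{itemize}
Given (A1) and (A2), assumption (A3) is known in the two cases of interest.

\emph{The G equation.} Let $\kappa\equiv1$ and let $V$ be as in Theorem~\ref{thm:homog}. For example, $V$ could consist of randomly rotated copies of a compactly supported vortex, centered at the points of a Mat\'ern hard-core process. Isotropy gives $\E[V]=0$. By \cite[Theorem 3.2]{Coop}, the supremum of $\theta(a,b)-C_0(1+|a-b|)$ over a cube of side $R\ge1$ exceeds $\lambda$ with probability at most $C_0R^de^{-\lambda/C_0}$. By \cite[Proposition 3.7 and the proof of Theorem 3.4]{Coop}, for $|x|\ge2$ and $\lambda\ge C_0|x|^{1/2}\log^3|x|$,
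\[\P\big[\,|\theta(0,x)-\mu|x||>\lambda\big]\le C_0\exp\big(-\lambda^{1/2}|x|^{-1/4}/C_0\big).\]
These two estimates give (A3).

\emph{Riemannian first-passage percolation.} Let $V\equiv0$, and let $\kappa$ be uniformly Lipschitz and bounded below by a positive constant. Then \eqref{control} is trivial. By \cite[Theorem 1]{ACS}, $|\theta(0,x)-\mu|x||>\lambda$ has probability at most $2\exp(-\lambda^2/(C_0|x|))$ for $|x|\ge2$ and $\lambda\ge C_0|x|^{2/3}\log^{1/2}|x|$, which gives \eqref{rough}. For the continuous white noise and Poisson models of \cite{ABR}, use \cite[Lemma 2.1]{ABR} instead.

\subsection{Structure of the paper}
Section~\ref{sec:amp} contains the high-dimensional mechanism, in an abstract directed model. Bending a path randomly by a relative amount $a$ costs energy of order $a^2$, but produces $e^{ca^2d}$ distinguishable alternatives. These alternatives are nearly independent, except possibly during a few short time intervals, which we treat recursively. Short bends are cheap, so a set of good paths of probability $e^{-Hd}$ can be made to have probability $e^{-o(d)}$ at almost no cost.

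In Section~\ref{sec:metric} we suppose that the error in the metric problem grows faster than $t^\chi$, and we select scales at which it is extremal. At those scales geodesics satisfy dimension-free estimates, and a pigeonhole argument finds an almost lossless path in a thin tube with probability $e^{-Hd}$. Section~\ref{sec:amp} makes such paths plentiful, which contradicts extremality. Section~\ref{sec:main} deduces the theorems.

\subsection{Notation}
We write $m:=d-1$ and $\R^d=\R\times\R^m$, and $a_1$ is the first coordinate of $a$. The closed ball of radius $r$ about the origin, in $\R^d$ or $\R^m$, is $B_r$. Constants $C,c>0$ depend \emph{only on $\chi$}, and in particular not on $d$. Constants $C_0,c_0>0$ may also depend on $d$ and the law of the environment. Both kinds may change from line to line.

We use two standard facts. First, $B_r\subset\R^m$ can be covered by $(1+2r/\rho)^m$ balls of radius $\rho$ centered in $B_r$, and it contains at least $(r/\rho)^m$ points at mutual distance at least $\rho$. Second, if $m\ge3$ and $e$ is a uniform unit vector in $\R^m$, then
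\begin{equation}\label{cap}
\P[e_1\ge\phi]\le e^{-m\phi^2/2}\quad(\phi\ge0),\qquad \P[e_1\ge\phi]\ge\tfrac\phi2e^{-4m\phi^2}\quad(0\le\phi\le\tfrac14),
\end{equation}
where $e_1$ denotes here the first coordinate of $e$. The lower bound holds because this coordinate has density at least $\frac12(1-s^2)^{m/2}$.

\section{Amplification estimates}\label{sec:amp}
In this section we fix $\alpha\in(0,\frac14]$ and $R\ge1$, and set
\[\beta:=\frac{1+\alpha}2,\qquad K:=\lceil8^{1/\alpha}\rceil,\qquad A:=(160KR)^2.\]
The \emph{mesh} $h$ is a negative power of $K$. The \emph{grid times} are $t_i:=ih$ for $0\le i\le N:=1/h$, and \emph{step} $i$ is $[t_{i-1},t_i]$. An \emph{interval} is a $K$-adic subinterval of $[0,1]$ of length at least $h$.

Let $\Xi_1,\dots,\Xi_N$ be independent random closed subsets of $\R^m\times\R^m\times\R$ with the following two properties.
\begin{itemize}
\item[(S)] For all $x',y'\in\R^m$, the set $\Xi_i+(x',y',0)$ has the same law as $\Xi_i$.
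\item[(L)] For every unit vector $e\in\R^m$ and $z\in\R$, the intersections of $\Xi_i$ with
\[\{(x,y,u):e\cdot x,\ e\cdot y\ge z+Rh^\beta\}\quad\text{and}\quad\{(x,y,u):e\cdot x,\ e\cdot y\le z-Rh^\beta\}\]
are independent.
\end{itemize}
Later, $(x,y,u)\in\Xi_i$ will mean that step $i$ can be crossed from $x$ to $y$ with a saving of $u$.

A \emph{chain} $\gamma=(x,u)$ on a union of intervals consists of a position $x_t\in\R^m$ for each grid time, and a number $u_i$ for each step, in that union. It is \emph{open at step $i$} if $(x_{t_{i-1}},x_{t_i},u_i)\in\Xi_i$, and \emph{open} if it is open at every step. A set of chains is called open if one of its members is. We write
\[\gamma+f:=(x+f,u),\qquad\cK(x):=\sum_i\frac{|x_{t_i}-x_{t_{i-1}}|^2}{2h}.\]
A chain is \emph{regular on the interval $I$} if there is $w\in\R^m$ with $|w|\le R|I|^{\beta-1}$ such that
\[|x_t|\le R+1-|I|^\beta\quad\text{and}\quad|x_t-x_{t'}-(t-t')w|\le R|t-t'|^\beta\qquad\text{for all grid times }t,t'\in I.\]

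\begin{defn}
Let $\gamma$ be a chain on the union of distinct intervals $I_1,\dots,I_q$ of length $\ell$. A \emph{repair of $\gamma$ at cost $b$} consists of an $\R^m$-valued function $f$ of the grid times and a family of nonoverlapping intervals in $\bigcup I_j$, called \emph{holes}, such that:
\begin{enumerate}
\item $|f|\le\ell^\beta$, $f$ vanishes at the endpoints of each $I_j$, and $f$ is affine on each hole;
\item $\cK(x+f)\le\cK(x)+b$, and the holes $J$ satisfy $\sum_J|J|^\alpha\le b$;
\item $\gamma+f$ is open at every step not contained in a hole.
\end{enumerate}
\end{defn}

Below, ``for small $h$ and large $d$'' means: for every sufficiently small $h$, and then for all $d$ beyond a threshold depending on $h$. The thresholds may depend on the named numerical parameters, but not on $\eta$, the laws of the $\Xi_i$, or the sets of chains. All sets of chains will be compact, so all events are Borel.

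\begin{prop}\label{prop:amp}
Let $\ell$ be a power of $K^{-1}$, let $q\ge1$, and let $\nu>0$. The following holds for small $h$ and large $d$. Let $I_1,\dots,I_q$ be distinct intervals of length $\ell$, and let $\cC$ be a compact set of chains on their union which are regular on each $I_j$. If $\eta\ge0$ and $\P[\cC\text{ is open}]\ge e^{-\eta d}$, then
\begin{equation}\label{amp}
\P\big[\text{some chain in $\cC$ has a repair at cost }A\ell^\alpha\eta+\nu\big]\ge e^{-\nu d}.
\end{equation}
\end{prop}

The point is that $A\ell^\alpha\to0$ as $\ell\to0$, however large $q$ is. Let $\mathsf P(\ell,q,b)$ denote the weaker statement that the proposition holds for every $\nu>0$, with $b$ added to the cost in \eqref{amp}. We first show that it suffices to treat one interval.

\begin{lem}\label{lem:tensor}
$\mathsf P(\ell,1,b)$ implies $\mathsf P(\ell,q,qb)$ for every $q$.
\end{lem}
\begin{proof}
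We use induction on $q$. If $\eta\ge q/A$, take $f=0$ and make each $I_j$ a hole. So assume $\eta\le q/A$, and let $\nu'>0$ be small in terms of $\nu$.

Let $\omega'$ consist of the sets $\Xi_i$ for the steps in $I_q$, and let $\omega$ consist of the others. Put $p(\omega'):=\P[\cC\text{ is open}\mid\omega']$ and $k_0:=\lceil\eta/\nu'\rceil+1$. Then
\[e^{-\eta d}\le\E[p]\le e^{-k_0\nu'd}+\sum_{k=1}^{k_0}e^{-(k-1)\nu'd}\,\P[p\ge e^{-k\nu'd}].\]
Hence for large $d$ there is $\eta'\in[0,\eta+2\nu']$ such that the event $E:=\{p\ge e^{-\eta'd}\}$ has probability at least $e^{-(\eta-\eta'+2\nu')d}$.

Let $\cC(\omega)$ be the set of $\gamma\in\cC$ whose restriction to $I_1\cup\dots\cup I_{q-1}$ has a repair at cost $A\ell^\alpha\eta'+(q-1)b+\nu'$. Let $F$ be the event that some chain in $\cC(\omega)$ is open on $I_q$. For $\omega'\in E$, apply the induction hypothesis to the restrictions of those chains of $\cC$ which are open on $I_q$. This gives $\P[F\mid\omega']\ge e^{-\nu'd}$ on $E$.

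Thus the $[0,1]$-valued variable $\P[F\cap E\mid\omega]/\P[E]$ has mean at least $e^{-\nu'd}$. It is therefore at least $\frac12e^{-\nu'd}$ with probability at least $\frac12e^{-\nu'd}$. For such $\omega$ we have $\P[F\mid\omega]\ge e^{-(\eta-\eta'+4\nu')d}$, and we apply $\mathsf P(\ell,1,b)$ to the restrictions to $I_q$ of the chains in $\cC(\omega)$. The two repairs concern the same chain and vanish at common endpoints, so they combine and their costs add. We obtain a repair at cost $A\ell^\alpha(\eta+4\nu')+qb+2\nu'$, with probability at least $\frac12e^{-2\nu'd}$.
\end{proof}

The next lemma says that chains which stay apart are almost independent. It is the only place where (L) is used, and it relies on $\beta>\frac12$.

\begin{lem}\label{lem:sep}
Let $r,\nu>0$. The following holds for small $h$ and large $d$. Let $\cC,\cC'$ be compact sets of chains on an interval, all satisfying $|x_t|\le R+1$ and $|x_{t_i}-x_{t_{i-1}}|\le3Rh^\beta$. Let $U$ be a set of steps in that interval, and let $\Xi'$ be obtained from $\Xi$ by resampling the $\Xi_i$ with $i\notin U$. Then the probability that there are $\gamma\in\cC$ open for $\Xi$ and $\gamma'\in\cC'$ open for $\Xi'$, with $|x_{t_i}-x'_{t_i}|\ge r$ for all $i\in U$, is at most
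\[e^{\nu d}\,\P[\cC\text{ is open}]\,\P[\cC'\text{ is open}].\]
\end{lem}
\begin{proof}
Put $\rho:=Rh^\beta$. For each $i\in U$, choose independently a uniform unit vector $e^i$ and a uniform $z_i\in[-R-1,R+1]$. Say that a chain is \emph{above} if $e^i\cdot x_{t_i}\ge z_i+4\rho$ for all $i\in U$, and \emph{below} if $e^i\cdot x_{t_i}\le z_i-4\rho$ for all $i\in U$. Consider the event that some chain in $\cC$ is above and open for $\Xi$, and the event that some chain in $\cC'$ is below and open for $\Xi'$. Given the $e^i$ and $z_i$, these are independent by (L). So both occur with probability at most $\P[\cC\text{ is open}]\,\P[\cC'\text{ is open}]$.

Now fix $\Xi$, $\Xi'$ and a pair $\gamma,\gamma'$ as in the statement, and put $\phi:=9\rho/r$. By \eqref{cap}, $e^i\cdot(x_{t_i}-x'_{t_i})\ge9\rho$ with probability at least $\frac\phi2e^{-4\phi^2d}$. In that case the suitable $z_i$ fill an interval of length at least $\rho$. So $\gamma$ is above and $\gamma'$ is below with probability at least
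\[\Big(\frac{\phi\rho}{4R+4}\Big)^Ne^{-4N\phi^2d}.\]
Since $N\phi^2=81R^2h^\alpha/r^2$ and the first factor does not depend on $d$, this is at least $e^{-\nu d}$ for small $h$ and large $d$.
\end{proof}

We now show that one random bend reduces the problem to four shorter intervals.

\begin{lem}\label{lem:bend}
$\mathsf P(\ell/K,4,b)$ implies $\mathsf P(\ell,1,b)$.
\end{lem}
\begin{proof}
Let $\cC$ be a compact set of regular chains on an interval $I$ of length $\ell$, with $p:=\P[\cC\text{ is open}]\ge e^{-\eta d}$. Let $\nu'>0$ be small in terms of $\nu$. Increasing $\eta$ by at most $\nu'$, we may assume $\eta\ge\nu'$. We may also assume $\eta\le1/A$, since otherwise we can make $I$ a hole. Set
\[\lambda:=80R\sqrt\eta\,\ell^\beta\le\frac{\ell^\beta}{2K},\qquad r:=\frac\lambda{40}.\]

\textit{Step 1. The bend.} Divide $I$ into consecutive intervals $I_1,\dots,I_K$ of length $\ell/K$. Let $v_0=v_K=0$, and let $v_1,\dots,v_{K-1}$ be independent and uniform on the sphere of radius $\lambda$ in $\R^m$. Let $f$ be the function which is affine on each $I_j$ and goes from $v_{j-1}$ to $v_j$ there. Denote its law by $\pi$.

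The slope of $f$ is at most $\ell^{\beta-1}$. Since $K^{1-\beta}\ge2$ and $\lambda+(\ell/K)^\beta\le\ell^\beta$, the chain $\gamma+f$ is regular on each $I_j$ for every $\gamma\in\cC$. Its increments over a time $t$ are at most $3Rt^\beta$.

Call $f$ \emph{typical for} $\gamma=(x,u)$ if
\[|v_j\cdot(x_t-x_{t'})|\le\lambda^2/20\quad\text{and}\quad|v_j\cdot v_{j'}|\le\lambda^2/20\]
for all $j\ne j'$ and all grid times $t,t'\in I$. By \eqref{cap}, for large $d$ this has probability at least $\frac12$ for each $\gamma\in\cC$. Write $\Delta_j$ for the increment over $I_j$. If $f$ is typical for $\gamma$, then
\begin{equation}\label{bendcost}
\cK(x+f)-\cK(x)=\frac K\ell\sum_{j=1}^K\Big(\Delta_jx\cdot\Delta_jf+\frac12|\Delta_jf|^2\Big)\le\frac{3K^2\lambda^2}\ell=\frac34A\ell^\alpha\eta.
\end{equation}

Let $\gamma^f$ be the lexicographically least $\gamma\in\cC$ such that $\gamma+f$ is open, if there is one, and let $X^f$ denote the positions of $\gamma^f+f$. Call $(\Xi,f)$ \emph{successful} if $\gamma^f$ exists and $f$ is typical for it. By (S), $\gamma^f$ exists with probability $p$, and its law does not depend on $f$. So the successful pairs have $(\P\otimes\pi)$-measure at least $p/2$.

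\textit{Step 2. Crowded steps.} For a successful pair $(\Xi,f)$, call step $i$ \emph{crowded} if
\[\pi\big\{f':(\Xi,f')\text{ is successful and }|X^{f'}_{t_i}-X^f_{t_i}|\le r\big\}>p.\]
Fix $\Xi$ and $i$. Among the points $X^f_{t_i}$ for which step $i$ is crowded, choose a maximal set $Z_i$ with mutual distances greater than $2r$. The balls of radius $r$ around its points are disjoint, so $|Z_i|\le1/p$. Whenever step $i$ is crowded, $X^f_{t_i}$ is within $2r$ of $Z_i$.

Consider steps $i$ in $I_k$ and $i'$ in $I_{k'}$, where $2\le k$ and $k+2\le k'\le K-1$. Then $f(t_{i'})-f(t_i)$ is a combination of four distinct vectors among $v_1,\dots,v_{K-1}$, with coefficients in $[-1,1]$. One of them, say $v_j$, has a coefficient of modulus at least $\frac12$. The index $j$ depends only on $i$ and $i'$. For successful $(\Xi,f)$, typicality gives
\[|v_j\cdot(X^f_{t_{i'}}-X^f_{t_i})|\ge\big(\tfrac12-\tfrac4{20}\big)\lambda^2.\]
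If both steps are crowded, there are therefore $z\in Z_i$ and $z'\in Z_{i'}$ with
\[|v_j\cdot(z'-z)|\ge\lambda^2/5,\qquad|z'-z|\le4R\ell^\beta.\]
For fixed $z,z'$, this has $\pi$-probability at most $2e^{-8\eta m}\le2e^{-4\eta d}$ by \eqref{cap}. Now sum over $z,z',i,i'$. For every $\Xi$, the successful $f$ with two such crowded steps have $\pi$-measure at most
\[2N^2p^{-2}e^{-4\eta d}\le2N^2e^{-\nu'd}p\le p/4\]
for large $d$.

For each remaining successful pair, there is $k\in\{2,\dots,K-2\}$ such that all crowded steps lie in
\[S:=I_1\cup I_k\cup I_{k+1}\cup I_K.\]
So for some deterministic $k$, the set $\cG$ of successful pairs with no crowded step outside $S$ has measure at least $p/(4K)$. Let $U$ be the set of steps of $I$ which are not in $S$.

\textit{Step 3. A second moment.} Let $\Xi_U:=(\Xi_i)_{i\in U}$ and $Y:=(\P\otimes\pi)[\cG\mid\Xi_U]$, so that $p/(4K)\le\E[Y]\le p$. Let $\Xi'$ be as in Lemma~\ref{lem:sep}, and let $f'$ be an independent copy of $f$. Then $\E[Y^2]$ is the probability that $(\Xi,f)$ and $(\Xi',f')$ both belong to $\cG$. Let $X$ and $X'$ be the two corresponding sequences of positions.

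Fix $\Xi'$, a step $i\in U$ and a point $z$. The set of $f'$ with $(\Xi',f')\in\cG$ and $|X'_{t_i}-z|\le r/2$ has $\pi$-measure at most $p$. Indeed, if it is nonempty, then step $i$ is not crowded for any one of its members, and all the others are within distance $r$ of that member at time $t_i$. Hence the pairs with $|X_{t_i}-X'_{t_i}|\le r/2$ for some $i\in U$ contribute at most $Np\,\E[Y]\le Np^2$.

For the other pairs, fix $f$ and $f'$ and apply Lemma~\ref{lem:sep} to $\cC+f$ and $\cC+f'$. This is legitimate because $r/2\ge R\sqrt{\nu'}\ell^\beta$. By (S), each of these sets is open with probability $p$. Altogether, $\E[Y^2]\le(N+e^{\nu'd})p^2$. The Paley--Zygmund inequality gives, for large $d$,
\begin{equation}\label{PZ}
\P\big[Y\ge p/(8K)\big]\ge e^{-2\nu'd}.
\end{equation}

\textit{Step 4. Conclusion.} Fix $\Xi_U$ in the event in \eqref{PZ}. Let $\cC'$ consist of the restrictions to $S$ of all chains $\gamma+f$ such that $\gamma\in\cC$, $f$ is typical for $\gamma$, and $\gamma+f$ is open on $U$. This is a compact set of chains, regular on each of the four intervals. Given $\Xi_U$, it is open with probability at least $Y\ge e^{-(\eta+\nu')d}$.

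By $\mathsf P(\ell/K,4,b)$, with conditional probability at least $e^{-\nu'd}$ some member of $\cC'$ has a repair $g$ at cost $\frac18A\ell^\alpha(\eta+\nu')+b+\nu'$. Extend $g$ by zero. Then $f+g$, with the same holes, is a repair of $\gamma$. By \eqref{bendcost} its cost is at most $A\ell^\alpha(\eta+\nu')+b+\nu'$. Such a repair exists with probability at least $e^{-3\nu'd}$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:amp}]
The statement $\mathsf P(\ell,1,\ell^\alpha)$ is trivial: make the whole interval a hole. By Lemmas~\ref{lem:tensor} and~\ref{lem:bend}, $\mathsf P(\ell/K,1,b)$ implies $\mathsf P(\ell,1,4b)$. Since $4K^{-\alpha}\le\frac12$, we obtain $\mathsf P(\ell,1,2^{-j}\ell^\alpha)$ for every $j$. Absorbing $2^{-j}\ell^\alpha$ into $\nu$ gives $\mathsf P(\ell,1,0)$, and Lemma~\ref{lem:tensor} gives $\mathsf P(\ell,q,0)$.
\end{proof}

\section{The metric problem}\label{sec:metric}
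We return to an environment satisfying (A1)--(A3). Fix $\chi\in(0,\frac12]$, and put $\alpha:=\chi/2$ and $\beta:=(1+\alpha)/2$. Rescaling time, we assume $\mu=1$. Subadditivity and \eqref{rough} give
\begin{equation}\label{mean}
\E[\theta(a,b)]\ge|b-a|.
\end{equation}
For a path from $a$ to $b$ of duration $T$ and a unit vector $e$, we call $e\cdot(b-a)-T$ its \emph{gain in direction $e$}. When no direction is named, $e$ is the first basis vector $e_1$. Gains add under concatenation.

\subsection{Scales}
To obtain constants independent of $d$, we build the dimension into our measure of size. We write $X\le\cO(Q)$ if
\[\P[X>uQ]\le e^{-d\sqrt u}\qquad\text{for all }u\ge1.\]
This implies $\E[X_+]\le2Q$. Union bounds give the following two rules:
\begin{align}
X_j\le\cO(Q)\text{ for at most $e^{kd}$ indices }j\quad&\Longrightarrow\quad\max_jX_j\le\cO\big((k+1)^2Q\big),\label{maxrule}\\
X_j\le\cO(Q_j)\text{ for }j=1,2,\dots\quad&\Longrightarrow\quad\sum_jX_j\le\cO\Big(\sum_j(j+1)^2Q_j\Big).\label{sumrule}
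\end{align}

For $t\ge0$, let $D(t)$ be the least $Q\ge1$ such that $\theta^*(0,te_1)-t\le\cO(Q)$. By isotropy, $\theta^*(a,b)-|b-a|\le\cO(D(|b-a|))$ for all $a,b$. By (A3), $D(t)\le C_0(1+t)^{3/4}$. The goal of this section is the following bound.

\begin{thm}\label{thm:D}
There is $d_0(\chi)$ such that $\sup_{t\ge0}D(t)/(1+t)^\chi<\infty$ whenever $d\ge d_0$.
\end{thm}

Let $\psi(s):=\max\{s^\chi,s\}$, and note that $\psi(ss')\le\psi(s)\psi(s')$.

\begin{defn}
A \emph{scale} is a pair $(n,\sigma)$ with $1\le\sigma\le10^{-8}n$ such that
\[D(t)\le\sigma\,\psi\Big(\frac{1+t}n\Big)\qquad\text{for all }t\ge0.\]
Its \emph{width} is $W:=\sqrt{n\sigma}$.
\end{defn}
If $(n,\sigma)$ is a scale, then so is $(\tau n,\psi(\tau)\sigma)$, provided that it satisfies the first two inequalities. In particular, $(\tau n,\tau\sigma)$ is a scale of width $\tau W$ for every $\tau\ge1$.

We also record a rough localization. Let $\cG_n$ be the event that every geodesic with endpoints in $B_{n^{1.001}}$ stays within distance $n^{0.9}$ of the segment joining them. Then
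\begin{equation}\label{Gn}
\P[\cG_n^c]\le C_0\exp(-n^{c_0}).
\end{equation}
Indeed, by (A3) and a union bound over a fine lattice, outside an event of this probability we have $|\theta(a,b)-|b-a||\le n^{0.77}$ for all $a,b\in B_{n^{1.01}}$. A geodesic from $a$ to $b$ then cannot leave the ellipsoid $\{z:|z-a|+|b-z|\le|b-a|+3n^{0.77}\}$.

\subsection{Dimension-free estimates}
In this subsection, $(n,\sigma)$ is a scale. We first connect all points of a cylinder to a fixed point.

\begin{lem}\label{lem:connect}
Let $n/16\le t\le n$ and $Q:=[0,t]\times B_{200W}$. Then
\[\sup_{a\in Q}\big(\theta(a,2te_1)-(2t-a_1)\big)\le\cO(C\sigma),\qquad\sup_{a\in Q}\big(\theta(-te_1,a)-(t+a_1)\big)\le\cO(C\sigma).\]
\end{lem}
\begin{proof}
We prove the first bound; the second is proved in the same way. A \emph{cell} of generation $j$ is a set $z+2^{-j}Q$, and its \emph{anchor} is $z+2^{1-j}te_1$. Starting from $Q$, cover each cell $z+2^{1-j}Q$ by at most $2\cdot5^m$ children of the form $z+2^{1-j}(s,w)+2^{-j}Q$, with $s\in\{0,t/2\}$ and $|w|\le200W$. There are at most $e^{2jd}$ cells in generation $j$. We stop at the first generation $j_0$ with $3\cdot2^{-j_0}t\le1$. Since $200W\le t$, each cell of that generation lies within distance $1$ of its anchor.

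The vector from the anchor $p$ of a child in generation $j$ to the anchor $p'$ of its parent is $2^{1-j}(t-s,-w)$. Its length is at most $2^{2-j}n$, and exceeds its first coordinate by at most $C2^{-j}\sigma$. Hence, for $j\le j_0$,
\[\theta^*(p,p')-(p'_1-p_1)\le\cO(C2^{-j\chi}\sigma).\]
By \eqref{maxrule}, the maximum of the left side over generation $j$ is at most $\cO(Cj^22^{-j\chi}\sigma)$. Join $a$ to $2te_1$ through the anchors of a sequence of cells containing it, and apply \eqref{sumrule}.
\end{proof}

Large gains must be rare, since otherwise they could be used to violate \eqref{mean}.

\begin{lem}\label{lem:tube}
Let $\cT:=[0,n]\times B_W$. For every integer $k\ge1$, the probability that some path in $\cT$ has gain greater than $Ck\sigma$ is at most $e^{-kd}$.
\end{lem}
\begin{proof}
\textit{Step 1.} Suppose that, with probability greater than $e^{-d}$, some path in $\cT$ has gain at least $u>0$. Choose $e^{4m}\ge e^{2d}$ or more points $w\in B_{3e^4W}$ at mutual distance at least $3W$. The translates $\cT+(0,w)$ lie in $[0,n]\times B_{200W}$ and carry independent environments. So the event $E$ that one of them contains a path with gain at least $u$ has probability at least $\frac12$. Joining the ends of this path to $-ne_1$ and $2ne_1$ by Lemma~\ref{lem:connect}, we get
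\[\theta(-ne_1,2ne_1)-3n\le Y-u\mathbf 1_E,\qquad Y\le\cO(C\sigma).\]
On $E^c$ we have used a constant path of duration zero. Taking expectations and using \eqref{mean} gives $u\le C\sigma$. Thus there is $u=C\sigma$ for which the probability in question is at most $e^{-d}$.

\textit{Step 2.} Put $j_0:=-2$. Let $j_{l+1}$ be the least integer $j$ such that some path in $\cT\cap\{j_l+2\le a_1\le j\}$ has gain at least $u$, or $\infty$ if there is none. The event $\{j_l=j\}$ is determined by the environment in $\{a_1\le j\}$. So (A2) gives $\P[j_k<\infty]\le e^{-kd}$.

Suppose $j_k=\infty$. The slabs $\{j_l+2\le a_1\le j_{l+1}-1\}$ with $j_l<\infty$ number at most $k$ and are separated by gaps of width $3$. No path in $\cT$ contained in one of them has gain at least $u$. A path in $\cT$ from $a$ to $b$, with $a_1<b_1$, contains disjoint subpaths which cross the parts of these slabs between the levels $a_1$ and $b_1$ and stay inside them. Its duration is therefore at least $b_1-a_1-k(u+3)$.
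\end{proof}

\begin{prop}\label{prop:cyl}
There is a random variable $Z\ge1$, with $Z\le\cO(C)$, such that the following hold for all $a,b\in[0,n]\times B_W$ with $b_1-a_1\ge n/4$.
\begin{enumerate}
\item $\theta(a,b)\le|b-a|+Z\sigma$.
\item If a geodesic from $a$ to $b$ stays in $[-n,2n]\times B_n$, then it stays in $\R\times B_{\sqrt ZW}$, and $\theta(a,b)\ge|b-a|-Z\sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
\textit{Step 1.} Put $t:=n/16$. Suppose $a_1\in[it,(i+1)t]$ and $b_1\in[jt,(j+1)t]$, so that $j\ge i+3$. Travel from $a$ to $(i+2)te_1$, then to $(j-1)te_1$, and then to $b$. Lemma~\ref{lem:connect} and the definition of a scale give, uniformly in $a$ and $b$,
\begin{equation}\label{loss}
\theta(a,b)\le b_1-a_1+Z_1\sigma,\qquad Z_1\le\cO(C).
\end{equation}
This proves (1).

\textit{Step 2.} The \emph{radius} of a path is its greatest distance from the axis $\R e_1$. We claim that there is $Z_2\le\cO(C)$ such that every path in $[-n,2n]\times B_n$ which starts in $\R\times B_W$ satisfies
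\begin{equation}\label{gain}
\text{gain}\le Z_2\sigma-c\,(\text{radius})^2/n.
\end{equation}
Together with \eqref{loss} and the inequality $|b-a|\le b_1-a_1+8\sigma$, this gives (2).

Let $\lambda_0\ge4$ be a large power of $2$, depending only on $\chi$. Consider the powers of two $\lambda\ge\lambda_0$ with $\lambda W\le2n$. Put $\cT_\lambda:=[-n,2n]\times B_{\lambda W}$ and $\phi:=\lambda W/(48n)$. We use the direction $e_1$ and the directions $e_w:=(1,\phi w)/\sqrt{1+\phi^2}$, where $w$ ranges over a $\frac12$-net of the unit sphere in $\R^m$ with at most $5^m$ points. Call $\lambda$ \emph{good} if no path in $\cT_\lambda$ has gain greater than $\lambda^2\sigma/10^4$ in any of these directions.

For each direction, $\cT_\lambda$ lies in a cylinder with that direction as axis, of length $2\lambda n$ and radius $2\lambda W$. Apply Lemma~\ref{lem:tube} to the scale $(2\lambda n,2\lambda\sigma)$ with $k=\lfloor c\lambda\rfloor$. If $\lambda_0$ is large, $\lambda$ is good with probability at least $1-e^{-c\lambda d}$. Let $\lambda_*$ be twice the largest $\lambda$ which is not good, or $\lambda_0$ if all are good. Then $\lambda_*^2\le\cO(C)$.

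A path of radius at most $\lambda_*W$ has gain at most $\lambda_*^2\sigma$. This follows from goodness if $\lambda_*W\le2n$, and from the trivial bound $3n$ otherwise. Any other path has radius in $(\lambda W/2,\lambda W]$ for a good $\lambda$. Split it at its farthest point from the axis. The first part has displacement $(\Delta_1,\Delta')$ with $\Delta_1\le3n$ and $|\Delta'|\ge\lambda W/4$. For some $w$ in the net we have $w\cdot\Delta'\ge\lambda W/8$, and so
\[e_w\cdot(\Delta_1,\Delta')\ge\Delta_1-\frac32n\phi^2+\frac{\phi\lambda W}{16}=\Delta_1+\frac{\lambda^2\sigma}{1536}.\]
Use goodness in direction $e_w$ for the first part and in direction $e_1$ for the second. The gain of the whole path is at most $(2\cdot10^{-4}-1/1536)\lambda^2\sigma\le-c\lambda^2\sigma$. This proves \eqref{gain} with $Z_2=C\lambda_*^2$.
\end{proof}

\subsection{Extremal scales}
For the rest of this section, suppose that $D(t)/(1+t)^\chi$ is unbounded. For $\delta>0$, the function
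\[t\mapsto\frac{D(t)}{(1+t)^\chi+\delta(1+t)^{4/5}}\]
is bounded. Choose a point $n$ at which it is at least half of its supremum, and put $\sigma:=2D(n)$. As $\delta\to0$ the supremum diverges, so $n\to\infty$ and $\sigma\to\infty$. We obtain a sequence of scales satisfying
\begin{equation}\label{record}
D(n)=\frac\sigma2,\qquad\sigma\le C_0n^{3/4},\qquad D(t)\le\sigma\max\Big\{\Big(\frac{1+t}n\Big)^\chi,\Big(\frac{1+t}n\Big)^{4/5}\Big\}.
\end{equation}
From now on, $n\to\infty$ along this sequence, and $n$ may be large in terms of all other parameters. We will show that $D(n)\le\sigma/4$ if $d$ is large.

For $(t,x)\in\R\times\R^m$, write $\pt{t,x}:=(nt,Wx)$, and let
\[G(a,b):=\sigma^{-1}\big(b_1-a_1-\theta(a,b)\big)\]
be the rescaled gain of a geodesic. For $a=\pt{t,x}$ and $b=\pt{t',x'}$ with $t'>t$,
\begin{equation}\label{parab}
\sigma^{-1}\big(|b-a|-(b_1-a_1)\big)\le\frac{|x'-x|^2}{2(t'-t)}.
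\end{equation}
The two sides differ by $o(1)$ as $n\to\infty$, locally uniformly on $\{t'>t\}$.

\begin{prop}\label{prop:unif}
Let $M\ge1$ and $t_0>0$. For large $n$ there is $Z\ge1$, with $Z\le\cO(C_M)$ for a constant $C_M$ depending only on $\chi$ and $M$, such that the following hold for all $a=\pt{t,x}$ and $b=\pt{t',x'}$ with $|t|,|t'|,|x|,|x'|\le M$ and $t'-t\ge t_0$.
\begin{enumerate}
\item $\theta(a,b)\le|b-a|+Z\sigma(t'-t)^\alpha$. In particular,
\begin{equation}\label{connector}
G(a,b)\ge-\frac{|x'-x|^2}{2(t'-t)}-Z(t'-t)^\alpha.
\end{equation}
\item On $\cG_n$, we have $\theta(a,b)\ge|b-a|-Z\sigma(t'-t)^\alpha$, and every geodesic from $a$ to $b$ stays within distance $ZW(t'-t)^\beta$ of the line through $a$ and $b$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $\tau\in2^\Z$ with $\tau/3\le t'-t\le2\tau/3$, so that $t_0\le\tau\le6M$. For large $n$, the pair $(\tau n,\psi(\tau)\sigma)$ is a scale, of width $W_\tau=W\sqrt{\tau\psi(\tau)}\ge\tau W$.

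Choose $s\in\frac\tau{12}\Z$ with $\tau/12\le t-s\le\tau/6$. The line through $a$ and $b$ passes through points $\pt{s,y}$ and $\pt{s+\tau,y'}$ with $y,y'\in B_{7M}$. Replace $y$ and $y'$ by the nearest points of a fixed $\frac\tau4$-net of $B_{7M}$. Consider the cylinder of length $\tau n$ and radius $W_\tau$ whose axis starts at $\pt{s,y}$ and points toward $\pt{s+\tau,y'}$. This axis makes an angle $o(1)$ with $e_1$. So for large $n$ the cylinder contains $a$ and $b$, and they are at least $\tau n/4$ apart along the axis.

For each $\tau$, at most $(CM/\tau)^{2d}$ cylinders arise in this way. Apply Proposition~\ref{prop:cyl} to each, using isotropy. On $\cG_n$, the hypothesis of its second part holds. By \eqref{maxrule}, the largest of the resulting variables is $Z_\tau\le\cO(C\log^2(CM/\tau))$. We may take $Z:=1+C\sum_\tau\tau^{-\alpha}\psi(\tau)Z_\tau$. Since $\alpha<\chi$, rule \eqref{sumrule} bounds it independently of $t_0$.
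\end{proof}

For $a\ne b$, let $\Cyl(a,b;r)$ be the closed cylinder of radius $r$ whose axis is the segment from $a$ to $b$, prolonged by $n^{0.9}$ at each end. We next find a regular geodesic which loses almost nothing.

\begin{lem}\label{lem:regular}
There is $R=R(\chi)\ge1$ such that, for every $t_0\in(0,1]$ and all large $n$, the following holds with probability at least $1/R$. There is a geodesic passing in order through points $p(t)=\pt{t,x(t)}$, $0\le t\le1$, such that $|x(t)|\le R$ and $G(p(0),p(1))\ge-\frac1{100}$. Moreover, whenever $t'-t\ge t_0$:
\begin{enumerate}
\item $|x(t')-x(t)|\le R(t'-t)^\beta$;
\item $\big|\theta(p(t),p(t'))-|p(t')-p(t)|\big|\le\frac R2\sigma(t'-t)^\alpha$;
\item the arc from $p(t)$ to $p(t')$ lies in $\Cyl\big(p(t),p(t');\frac R2W(t'-t)^\beta\big)$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix an integer $M$ with $2M^{-1/5}\le\frac1{100}$. Put $M':=MC_M+M$, with $C_M$ from Proposition~\ref{prop:unif}. With probability at least $1-3e^{-d}-o(1)\ge\frac12$, all of the following occur: the event $\cG_n$; the bound $G(0,\pt{M,0})\ge-2M^{4/5}$, by \eqref{record}; and the conclusions of Proposition~\ref{prop:unif}, both for $M$ with $Z\le C_M$ and for $M'$ with $Z\le C_{M'}$.

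Take a geodesic from $0$ to $\pt{M,0}$. For $0\le t\le M$, let $p(t)=\pt{t,x(t)}$ be its first point with first coordinate $nt$. The first application of the proposition gives $|x(t)|\le M'$. The second gives (2) and (3) on $[0,M]$, for large $R$.

For (1), let $\omega(\tau)$ be the supremum of $|x(t+\tau)-x(t)|/\tau$ over $t$. Each subinterval of $[0,M]$ of length $\tau\ge t_0$ lies in one of length $\tau':=\min\{2\tau,M\}$. On the latter, $x$ is within $C\tau^\beta$ of its chord by (3). So $\omega(\tau)\le\omega(\tau')+C\tau^{\beta-1}$. Since $\omega(M)\le C$ and $\beta<1$, iteration gives $\omega(\tau)\le C\tau^{\beta-1}$.

Finally, the arc after $p(M)$ has nonpositive gain, so $\sum_{i=1}^MG(p(i-1),p(i))\ge-2M^{4/5}$. Some term is at least $-\frac1{100}$. For some deterministic $i$ this happens with probability at least $1/(2M)$, and we translate by $-(i-1)ne_1$.
\end{proof}

\subsection{Improving an extremal scale}
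\begin{proof}[Proof of Theorem~\ref{thm:D}]
Take $R$ from Lemma~\ref{lem:regular}, and let $K$ and $A$ be as in Section~\ref{sec:amp}.

\textit{Step 1. Parameters.} We choose the following in order, each depending only on $\chi$.
\begin{itemize}
\item A small negative power $s$ of $K$. The smallness condition appears in Step 5, and involves only constants $C$ which do not depend on $s$.
\item A number $H$ such that $R^{-1}(3Rs^{-\beta})^{-m(1+1/s)}\ge e^{-Hd}$ for all $d\ge2$.
\item A power $\ell\le s$ of $K^{-1}$ with $A\ell^\alpha H\le s^\alpha/2$.
\item A mesh $h\le\ell$ and a threshold $d_0\ge10$ for which Proposition~\ref{prop:amp} holds with $q=(1-2s)/\ell$ and $\nu=s^\alpha/2$.
\item A number $\zeta>0$, very small in terms of $h$. We put $\delta:=R\zeta^\beta$.
\end{itemize}
Now fix $d\ge d_0$. Below, $C_h$ denotes a constant depending only on $\chi$ and $h$.

\textit{Step 2. The directed model.} Let $\cP_n$ be the set of triples $(a,b,u)\in\R^d\times\R^d\times\R$, with $a\ne b$, for which there is a path from $\pt a$ to $\pt b$ of duration $|\pt b-\pt a|-\sigma u$ which stays in $\Cyl(\pt a,\pt b;\frac R2Wh^\beta)$. This is a random closed subset of the locally compact space $\{a\ne b\}$. The closed subsets form a compact metrizable space in the Fell topology~\cite{Molchanov}. Convergence in this topology means that every point of the limit set is a limit of points of the approximating sets, and that every subsequential limit of such points belongs to the limit set. Passing to a subsequence, we assume that $\cP_n$ converges in law to a set $\cP$. By Skorokhod's theorem, we may treat the convergence as almost sure when comparing probabilities.

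The law of $\cP_n$ is invariant under rigid motions of the unscaled space, acting on $a$ and $b$ and fixing $u$. Consider the rotation by the angle $|v|W/n$ from $e_1$ toward $(0,v)$. In rescaled coordinates it converges locally uniformly, together with its inverse, to the shear $(t,x)\mapsto(t,x+tv)$. Hence the law of $\cP$ is invariant under all maps $(t,x)\mapsto(t,x+y+tv)$.

Let $\Xi_i$ be the set of $(x,y,u)$ for which there is $(a,b,u)\in\cP$ with
\[a\in\{t_{i-1}+\zeta\}\times(x+B_\delta),\qquad b\in\{t_i-\zeta\}\times(y+B_\delta).\]
This set is closed, and it satisfies (S) by the invariance just proved.

The restriction of $\cP_n$ to a relatively compact open set of triples is determined by the environment in the corresponding cylinders. In rescaled coordinates, the prolongation by $n^{0.9}$ is $o(1)$. For different $i$, the relevant cylinders are separated by time gaps of order $\zeta$. For the two sets in (L), they lie strictly on opposite sides of the hyperplane $e\cdot x=z$, since $\delta\le Rh^\beta/8$. By (A2), these restrictions are independent for large $n$. Restriction to an open set is continuous in the Fell topology, so independence passes to the limit. Thus the $\Xi_i$ are independent and satisfy (L).

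\textit{Step 3. A rare open chain.} Apply Lemma~\ref{lem:regular} with $t_0=\zeta$. Cover $B_R$ by at most $(3Rs^{-\beta})^m$ balls of radius $s^\beta$. By the pigeonhole principle, and after passing to a further subsequence, there are deterministic points $y_0,\dots,y_{1/s}\in B_R$ with the following property. With probability at least $e^{-Hd}$, there is a geodesic as in the lemma with $|x(js)-y_j|\le s^\beta$ for all $j$. Let $y(t)$ be the piecewise affine function with $y(js)=y_j$. Necessarily $|y_{j+1}-y_j|\le3Rs^\beta$.

For a chain $\gamma$ and a set $J$ of consecutive steps, write $\Delta_Jx$ for the increment of $x$ over $J$, and put
\[v_J(\gamma):=\sum_{i\in J}\Big(u_i-\frac{|x_{t_i}-x_{t_{i-1}}|^2}{2h}\Big).\]
Let $\cC$ be the compact set of chains on $[s,1-s]$ which satisfy
\begin{gather}
|x_t|\le R,\qquad|u_i|\le R,\qquad|x_t-x_{t'}|\le R|t-t'|^\beta,\qquad|x_t-y(t)|\le2Rs^\beta,\label{C1}\\
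v_J(\gamma)+\frac{|\Delta_Jx|^2}{2|J|}\le R|J|^\alpha\quad\text{for every $K$-adic interval $J\subset[s,1-s]$ with $|J|\ge h$},\label{C2}\\
v_{[s,1-s]}(\gamma)\ge-\tfrac1{100}-2Rs^\alpha.\label{C3}
\end{gather}
The geodesic produces such a chain. Take $x_t:=x(t)$. Let $a_i:=p(t_{i-1}+\zeta)$ and $b_i:=p(t_i-\zeta)$, and take $u_i:=\sigma^{-1}(|b_i-a_i|-\theta(a_i,b_i))$. Then \eqref{C1} follows from Lemma~\ref{lem:regular}. The same lemma and \eqref{parab} show that each omitted arc, of rescaled length $\zeta$, has $|G|\le C\zeta^\alpha$. Hence, for $J=[t,t']$,
\[\big|v_J(\gamma)-G(p(t),p(t'))\big|\le C_h\zeta^\alpha+o(1).\]
Part (2) of the lemma, applied to $J$ and to the two end intervals $[0,s]$ and $[1-s,1]$, now gives \eqref{C2} and \eqref{C3} for small $\zeta$.

By parts (1) and (3) of the lemma, the triples $(a_i,b_i,u_i)$, in rescaled coordinates, belong to $\cP_n$ and lie in the positions required in the definition of $\Xi_i$. These configurations range over a fixed compact set. Letting $n\to\infty$, we conclude that $\P[\cC\text{ is open}]\ge e^{-Hd}$.

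The chains in $\cC$ are regular on every interval of length $\ell$, with $w=0$. By Proposition~\ref{prop:amp} and Step 1,
\begin{equation}\label{repaired}
\P[\text{some chain in $\cC$ has a repair at cost }s^\alpha]\ge e^{-d/2}.
\end{equation}

\textit{Step 4. Back to the environment.} Let $F_n$ be the following event. There are $\gamma\in\cC$, a function $f$ and a family of holes which satisfy conditions (1) and (2) of a repair at cost $s^\alpha$. Moreover, with $X:=x+f$, for each step $i$ outside the holes there is $(a_i,b_i,u_i')\in\cP_n$ such that $|u_i'-u_i|\le\zeta$ and
\begin{align*}
a_i&\in[t_{i-1}+\tfrac\zeta2,\,t_{i-1}+\tfrac{3\zeta}2]\times(X_{t_{i-1}}+B_{2\delta}),\\
b_i&\in[t_i-\tfrac{3\zeta}2,\,t_i-\tfrac\zeta2]\times(X_{t_i}+B_{2\delta}).
\end{align*}
By \eqref{repaired} and the convergence of $\cP_n$, we have $\P[F_n]\ge e^{-d}$ for large $n$. By \eqref{C1} and the bound $|f|\le\ell^\beta$, the event $F_n$ is determined by the environment in the thin tube
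\[\cT:=\{\pt{t,x}:0\le t\le1,\ |x-y(t)|\le r\},\qquad r:=10Rs^\beta.\]

Let $Z\le\cO(C)$ be the variable of Proposition~\ref{prop:unif} for $M=R+2$ and $t_0=\zeta/2$. We use only \eqref{connector}. Put $P:=\pt{s/2,y(0)}$ and $P':=\pt{1-s/2,y(1)}$. We claim that, on $F_n$,
\begin{equation}\label{tubegain}
G(P,P')\ge-\tfrac1{100}-CZs^\alpha.
\end{equation}

For a step $i$ outside the holes, follow the path given by $\cP_n$, and join its ends to $\pt{t_{i-1},X_{t_{i-1}}}$ and $\pt{t_i,X_{t_i}}$. By \eqref{parab} and \eqref{connector}, the rescaled gain over this step is at least
\[u_i-\frac{|X_{t_i}-X_{t_{i-1}}|^2}{2h}-C_hZ\zeta^\alpha.\]
Across a hole $J$, use a geodesic. Since $f$ is affine on $J$, the left side of \eqref{C2} is the same for $\gamma+f$ as for $\gamma$. So by \eqref{connector}, the rescaled gain across $J$ is at least
\[-\frac{|\Delta_JX|^2}{2|J|}-Z|J|^\alpha\ge v_J(\gamma+f)-(Z+R)|J|^\alpha.\]
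We add these bounds. We have $v_{[s,1-s]}(\gamma+f)\ge v_{[s,1-s]}(\gamma)-s^\alpha$ and $\sum_J|J|^\alpha\le s^\alpha$, and we choose $\zeta$ so that $NC_h\zeta^\alpha\le s^\alpha$. By \eqref{C3}, the total is at least $-\frac1{100}-CZs^\alpha$. Finally, $|X_s-y(0)|$ and $|X_{1-s}-y(1)|$ are at most $5Rs^\beta$. So by \eqref{connector}, the connections from $P$ and to $P'$ lose at most $CZs^\alpha$. This proves \eqref{tubegain}.

\textit{Step 5. Independent trials.} Put $z:=\pt{0,y(0)}$. Let $z'$ be the point at distance $n$ from $z$ in the direction of $\pt{1,y(1)}$. Its rescaled coordinates are $(1,y(1))+o(1)$, and $z'_1-z_1\le n$. By isotropy, $\theta^*(z,z')$ has the law of $\theta^*(0,ne_1)$.

Let $1\le u\le n$. Choose $\lceil e^{3d}u\rceil$ points $w_j\in\R^m$ at mutual distance at least $3r$, with $|w_j|\le Cru^{1/m}$. Let $F_n^j$, $Z_j$, $P_j$, $P_j'$ be the translates of $F_n$, $Z$, $P$, $P'$ by $\pt{0,w_j}$. Since $y$ is Lipschitz, the translates of $\cT$ are at mutual distance greater than $1$ for large $n$, uniformly in $u$. So the $F_n^j$ are independent, and the probability that none occurs is at most
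\[\exp(-e^{2d}u)\le\tfrac12e^{-d\sqrt u}.\]

Since $W\le C_0n^{7/8}$ and $m\ge9$, we have $W|w_j|=o(n)$ uniformly in $u$ and $j$. So $|P_j-z|$ and $|z'-P_j'|$ are at most $sn-1$. By \eqref{record} and \eqref{parab},
\[\theta^*(z,P_j)+\theta^*(P_j',z')\le(P_j-z)_1+(z'-P_j')_1+\sigma\Big(\frac{C(|w_j|^2+r^2)}s+s^\chi Y_j\Big),\qquad Y_j\le\cO(C).\]
Here $(|w_j|^2+r^2)/s\le Cs^\alpha u$. By a union bound, $\max_j(Y_j+Z_j)\le Cu$ outside an event of probability $\frac12e^{-d\sqrt u}$. Combining these facts with \eqref{tubegain}, we find that with probability at least $1-e^{-d\sqrt u}$,
\[\theta^*(z,z')\le n+\sigma\big(\tfrac1{100}+Cs^\alpha u\big).\]
This constant $C$ depends only on $\chi$, and not on $s$. We choose $s$ in Step 1 so that $Cs^\alpha\le\frac15$. Then
\[\P[\theta^*(0,ne_1)>n+u\sigma/4]\le e^{-d\sqrt u}\]
for $1\le u\le n$. For $u\ge n$, the same inequality follows from \eqref{control} once $n$ and $\sigma$ are large. Hence $D(n)\le\sigma/4$, which contradicts \eqref{record}.
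\end{proof}

\section{Proofs of the main results}\label{sec:main}
It suffices to prove both theorems for $\chi\le\frac12$.

\subsection{Fluctuations of passage times}
\begin{proof}[Proof of Theorem~\ref{thm:fpp}]
We again normalize $\mu=1$, and by isotropy we take $x=ne_1$. For bounded $n$ the statement follows from (A3), so let $n$ be large. By Theorem~\ref{thm:D}, $(n,\sigma)$ is a scale with $\sigma=C_0n^\chi$. Let $Z$ be given by Proposition~\ref{prop:cyl}.

We always have $\theta(0,x)\le n+Z\sigma$. On $\cG_n$ we also have $\theta(0,x)\ge n-Z\sigma$, and every geodesic from $0$ to $x$ stays within distance $\sqrt{Zn\sigma}$ of the axis. Therefore
\[\P\big[\,|\theta(0,x)-n|>\lambda n^\chi\big]\le C_0e^{-c_0\sqrt\lambda}+\P[\cG_n^c]\,\mathbf 1_{\lambda\le n},\]
where we used $\theta\ge0$ to drop the last term for $\lambda>n$. With \eqref{Gn}, this gives the tail bound. The bounds on the variance and the mean follow by integration and \eqref{mean}. The statement about geodesics follows because $\sqrt{Zn\sigma}\le n^{1/2+\chi}$ unless $Z\ge c_0n^\chi$.
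\end{proof}

\subsection{Homogenization of solutions}
Let $\kappa\equiv1$, and let $\mathcal R_t(x)$ be the set of endpoints of paths of duration $t$ starting at $x$. The viscosity solutions of \eqref{G} and \eqref{Gbar} are given by the control formulas
\begin{equation}\label{rep}
u^\varepsilon(t,x)=\sup_{\varepsilon\mathcal R_{t/\varepsilon}(x/\varepsilon)}u_0,\qquad\overline u(t,x)=\sup_{x+B_{t/\mu}}u_0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:homog}]
Let $d$ be so large that Theorem~\ref{thm:fpp} holds with exponent $\chi/2$, and put $\Lambda:=L+3+1/\mu$. For an integer $T$, consider the event that
\begin{equation}\label{all}
|\theta(a,b)-\mu|b-a||\le T^\chi\qquad\text{for all }a,b\in B_{\Lambda T}.
\end{equation}
Apply Theorem~\ref{thm:fpp} to all pairs of points of a fine lattice in $B_{\Lambda T+1}$, and use \eqref{control} to reach the nearest lattice points. This shows that \eqref{all} fails with probability at most $C_0\exp(-T^{c_0})$. Let $T_0$ be the least integer $T_0\ge2$ such that \eqref{all} holds for all integers $T\ge T_0$. Then $\E[\exp(T_0^{c_0})]<\infty$, after decreasing $c_0$.

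Let $t\ge T_0$, $|x|\le t$ and $T:=\lceil t\rceil$. If $y\in\mathcal R_t(x)$, then $y\in B_{\Lambda T}$, and \eqref{all} gives $\mu|y-x|\le t+T^\chi$. Conversely, suppose that $\mu|y-x|\le t-T^\chi$. Then some path from $x$ reaches $y$ by time $t$. Continue it by repeated round trips between $y$ and $y+e_1$, each of duration at most $2\mu+2T^\chi$. At time $t$, the path is within distance $C_0t^\chi$ of $y$.

So the Hausdorff distance between $\mathcal R_t(x)$ and $x+B_{t/\mu}$ is at most $C_0t^\chi$. Apply this at $(t/\varepsilon,x/\varepsilon)$ and use \eqref{rep}. For $t\ge\varepsilon T_0$ and $|x|\le t$, we obtain
\[|u^\varepsilon(t,x)-\overline u(t,x)|\le C_0\Lip(u_0)\,\varepsilon\,(t/\varepsilon)^\chi.\qedhere\]
\end{proof}

\end{document}
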